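\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ro}{\mathring R}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ot}{O}

\title[Unstable negative Einstein manifolds]
{Unstable compact Einstein manifolds with negative scalar curvature}
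\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It has been conjectured that a compact Einstein manifold with non-positive scalar curvature is never unstable for the total scalar curvature functional. We disprove this in every dimension $n\geq4$. For each $k$, we construct a closed $n$-manifold with $k+1$ non-degenerate Einstein metrics of Einstein factor $-(n-1)$, whose coindices are $0,1,\dots,k$ and whose volumes are distinct.

The metrics arise from hyperbolic manifolds by replacing tubes around closed geodesics with Riemannian Schwarzschild--anti-de Sitter metrics. The main step is to determine the nullity and the coindex of the latter, for all masses and all dimensions. A Casimir estimate reduces this to two representations of the orthogonal group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The spectrum of the Lichnerowicz Laplacian $\Delta_L$ governs the position of an Einstein metric among its neighbours. Let $(M,g)$ be a closed Einstein manifold, with $\Rc(g)=Eg$. Then $g$ is a critical point of the total scalar curvature on the space $\mathcal C$ of metrics with constant scalar curvature and volume $\vol(g)$. The second variation along a TT-tensor $h$ (a trace-free and divergence-free symmetric $2$-tensor) is $-\frac12\int_M\langle\Delta_Lh-2Eh,h\rangle$; see \cite[Ch.~4]{Besse}. If $\lambda_L$ denotes the least eigenvalue of $\Delta_L$ on TT-tensors, we call $g$
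\begin{itemize}
\item \emph{stable} if $\lambda_L>2E$, and \emph{semistable} if $\lambda_L\geq2E$;
\item \emph{unstable} if $\lambda_L<2E$;
\item \emph{non-degenerate} if $2E$ is not an eigenvalue of $\Delta_L$ on TT-tensors.
\end{itemize}
The \emph{coindex} of $g$ is the number of eigenvalues below $2E$ on TT-tensors, counted with multiplicity.

For $E>0$ there are many unstable metrics, such as products, and also many stable ones \cite{Schwahn,LT}. For $E<0$ the known results all point in one direction. Koiso \cite{Koiso} proved stability under negative sectional curvature, and for locally symmetric spaces of non-compact type without two-dimensional factors. Negative K\"ahler--Einstein metrics are semistable \cite{DWW}, and negative quaternion-K\"ahler metrics are stable \cite{KS}. Dai \cite{Dai} asked whether every compact Einstein manifold with $E\leq0$ is semistable. The survey of Schwahn and Semmelmann \cite[\S2.6]{SS} states as a conjecture that such a metric is always a local maximum on $\mathcal C$.

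Our main result shows that both statements fail in every dimension in which Einstein metrics need not have constant curvature.

\begin{theorem}\label{thm:main}
Let $n\geq4$, $k\geq1$ and $\Lambda>0$. There is a closed, connected, orientable $n$-manifold with metrics $g_0,\dots,g_k$ such that $\Rc(g_j)=-(n-1)g_j$ and
\begin{enumerate}
\item $g_j$ is non-degenerate and has coindex $j$;
\item $\lambda_L(g_j)<-\Lambda$ for $j\geq1$;
\item $\vol(g_0)<\vol(g_1)<\dots<\vol(g_k)$.
\end{enumerate}
In particular, $g_0$ is stable and $g_1,\dots,g_k$ are unstable.
\end{theorem}

By (2), the ratio $\lambda_L/|E|$ has no lower bound in a fixed dimension. By (3), a closed $4$-manifold can have arbitrarily many distinct negative Einstein factors at unit volume.

When $E<0$, being a local maximum on $\mathcal C$ is equivalent to each of the following: being a local maximum of the Yamabe functional \cite{BWZ}, scalar curvature rigidity \cite{DK}, and dynamical stability \cite{Kr}. (See \cite[\S\S2.2--2.4]{SS} for the definitions.) We therefore obtain the next consequence.

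\begin{corollary}
In every dimension $n\geq4$ there is a closed Einstein manifold with negative scalar curvature that is not a local maximum of the Yamabe functional, is not scalar curvature rigid, and is dynamically unstable under the volume-normalized Ricci flow.
\end{corollary}

We now describe the construction. For $a>0$, the Riemannian Schwarzschild--anti-de Sitter metric on $X=\R^2\times S^{n-2}$ is
\begin{equation}\label{eq:model}
g^a=\frac{dr^2}{V}+V\,d\tau^2+r^2g_S,\qquad
V=r^2+1-\frac{m}{r^{n-3}},\qquad m=a^{n-1}+a^{n-3}.
\end{equation}
Here $g_S$ is the unit round metric, $r\geq a$, and $\tau$ has period
\begin{equation}\label{eq:beta}
\beta(a)=\frac{4\pi}{V'(a)}=\frac{4\pi a}{(n-1)a^2+n-3}.
\end{equation}
This metric is smooth, complete and Einstein, with $E=-(n-1)$. For large $r$ it approaches the metric given by $m=0$, which is the hyperbolic metric around a closed geodesic of length $\beta(a)$ with trivial holonomy. As Hawking and Page \cite{HP} observed, each small period corresponds to two values of $a$, one small and one large. We take a closed hyperbolic manifold containing $k$ such geodesics with very wide tubes, replace each tube by one of the two models, and perturb the result to an Einstein metric. The perturbation and the count of unstable directions rest on the following result.

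\begin{theorem}\label{thm:model}
Let $n\geq4$ and $a_*=\sqrt{(n-3)/(n-1)}$. On square-integrable symmetric $2$-tensors of $(X,g^a)$, the operator $\Delta_L-2E$ has essential spectrum contained in $[n-2,\infty)$. Its kernel is trivial if $a\neq a_*$, and one-dimensional if $a=a_*$. Counting multiplicities, it has exactly one negative eigenvalue if $a<a_*$, and none if $a\geq a_*$.
\end{theorem}

Chru\'sciel, Delay and Klinger \cite{CDK} proved that the kernel is trivial for $n=4$ and $a\neq a_*$, and gave evidence for the same statement in higher dimensions; see also \cite{Klinger}. The negative mode of these non-compact metrics is familiar in physics. It was found by Gross, Perry and Yaffe \cite{GPY} in the Ricci-flat limit, and studied numerically by Prestidge \cite{Prestidge} for $n=4$.

We prove Theorem~\ref{thm:model} with the method that Lauret and Tolcachier \cite{LT}, building on \cite{SW}, used for positive homogeneous Einstein manifolds $G/K$. To compare the first Laplace eigenvalue with twice the Einstein factor, they single out the few representations of $G$ whose Casimir eigenvalue is below that of the adjoint representation, and decide by branching rules which of them have $K$-fixed vectors. We apply this to the fibre $S^{n-2}$. After a suitable Hardy inequality, the only negative term in the stability form involves one function on the fibre. For $n\geq5$ its coefficient is $2(n-3)$, which is both twice the Einstein factor of the fibre and the Casimir eigenvalue of the adjoint representation. In every dimension, only the trivial and the standard representations survive the resulting test, and we treat them directly.

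\begin{remark}
Gluing explicit Einstein metrics into hyperbolic manifolds goes back to Anderson's Dehn filling of cusps \cite{Anderson,Bamler}. It was carried out along submanifolds of codimension two by Fine and Premoselli \cite{FP} and by Hamenst\"adt and J\"ackel \cite{HJ}, who also exploit the smallness of the error in $L^2$. Our hyperbolic manifolds come from Agol's construction of short geodesics \cite{Agol}, in the form given by Belolipetsky and Thomson \cite{BT}. The Ricci-flat case of the conjecture is not addressed here.
\end{remark}

\subsection*{Organization of the paper}
Section~\ref{sec:notation} fixes the notation and collects standard formulas. Theorem~\ref{thm:model} is proved in Section~\ref{sec:spectral}. Section~\ref{sec:tubes} provides the hyperbolic manifolds, and Section~\ref{sec:gluing} completes the proof of Theorem~\ref{thm:main}.

\section{Notations and conventions}\label{sec:notation}

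Throughout, $n\geq4$ and $p=n-2$. Laplacians are non-negative, and vectors are identified with $1$-forms.

\begin{notation}[Stability operator]
For any metric $g$ on an $n$-manifold, we set
\[
P_g=\Delta_L+2(n-1),\qquad
\Delta_Lh=\nabla^*\nabla h+\Rc\circ h+h\circ\Rc-2\Ro h,
\]
where $\Ro$ is the action of the curvature on symmetric $2$-tensors, with $\Ro g=\Rc$. We write $Q_g$ for the quadratic form of $P_g$ on $H^1$. The derivative of $\Rc+(n-1)g$ along $h$ is $\frac12P_gh-\delta^*\mathcal B_gh$, where $\mathcal B_gh=\delta h+\frac12d\tr h$. The Weitzenb\"ock formula for $\|d^\nabla h\|^2+\|\delta h\|^2$ (see \cite[Ch.~12]{Besse}) gives
\begin{equation}\label{eq:weitz}
Q_g(h)\geq\int\big\langle\Rc\circ h+2(n-1)h-\Ro h,\,h\big\rangle .
\end{equation}
At points of constant curvature $-1$, the integrand equals $(n-2)|h|^2+(\tr h)^2$.
\end{notation}

\begin{lemma}\label{lem:TT}
Let $g$ be complete, of bounded geometry, with $\Rc=-(n-1)g$. Then every $L^2$ eigentensor of $P_g$ with eigenvalue $\lambda\leq0$ is a TT-tensor.
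\end{lemma}

\begin{proof}
On an Einstein manifold, $\tr$ and $\delta$ intertwine $\Delta_L$ with the Hodge Laplacian $\Delta_H$. Thus $\tr h$ and $\delta h$ lie in the $L^2$ kernel of the positive operator $\Delta_H+2(n-1)-\lambda$.
\end{proof}

\begin{notation}[Spherical representations]\label{not:reps}
We write $S^p=G/K$ with $G=\Ot(p+1)$ and $K=\Ot(p)$. An irreducible representation $\pi$ of $G$ is \emph{spherical} if it has a non-zero $K$-fixed vector. These are the representations $\pi_\ell$ on harmonic polynomials of degree $\ell\geq0$, with Casimir eigenvalues
\[
\lambda^{\pi_\ell}=\ell(\ell+p-1).
\]
The restriction $\pi_\ell|_K$ is the sum of the spaces of harmonic polynomials on $\R^p$ of degrees $0,\dots,\ell$, each occurring once. By Frobenius reciprocity, the $1$-forms of type $\pi_\ell$ on $S^p$ are exact, and there are no trace-free symmetric $2$-tensors of type $\pi_0$ or $\pi_1$.

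On a homogeneous bundle over $S^p$, the operator $\nabla^*\nabla$ is the Casimir operator of $G$ minus that of $K$. Let a function $\varphi$, a $1$-form $B$ and a trace-free symmetric tensor $C$ be of type $\pi_\ell$, and put $\lambda=\lambda^{\pi_\ell}$. Then
\begin{equation}\label{eq:casimir}
\|d\varphi\|^2=\lambda\|\varphi\|^2,\qquad
\|\mathcal DB\|^2=\zeta^2\|B\|^2,\qquad
\|\nabla C\|^2=(\lambda-2p)\|C\|^2,
\end{equation}
where $\mathcal DB$ is the trace-free symmetric part of $\nabla B$, and
\[
\zeta^2=(\lambda-p+1)-\frac\lambda p=\frac{(p-1)(\lambda-p)}{p}\qquad(\ell\geq1).
\]
\end{notation}

\begin{notation}[The model]\label{not:model}
We write $g^a=\gamma+r^2g_S$, where $\gamma$ is a metric on $\R^2$, and
\[
\mu=m\,r^{-p-1},\qquad z=r^2\mu,\qquad x=\sqrt V,\qquad\text{so that}\quad V=r^2+1-z.
\]
For $r>a$ we use the frame $e_1=x\,\partial_r$, $e_2=x^{-1}\partial_\tau$ of $\R^2$. One has $\Hess_\gamma r=\frac12V'\gamma$ and
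\begin{equation}\label{eq:V}
2V-2-rV'=-(p+1)z.
\end{equation}
The Laplacian of $g^a$ satisfies
\begin{equation}\label{eq:powers}
\Delta r^{-\alpha}=\big(\alpha(p+1-\alpha)+\alpha(p-1-\alpha)r^{-2}+\alpha^2\mu\big)\,r^{-\alpha}.
\end{equation}
The sectional curvatures of horizontal, mixed and vertical planes are $-1+\frac{p(p-1)}2\mu$, $-1-\frac{p-1}2\mu$ and $-1+\mu$. A trace-free symmetric $2$-tensor splits orthogonally as
\begin{equation}\label{eq:split}
h=\varphi\,\Theta+A+\widehat B+C,\qquad \Theta=\frac{p\,\gamma-2r^2g_S}{\sqrt{2pn}},\quad|\Theta|=1,
\end{equation}
with $A$ horizontal and trace-free, $\widehat B$ mixed, and $C$ vertical and trace-free. On the four summands, $\Ro$ acts by the scalars
\begin{equation}\label{eq:Ro}
1+\tfrac{(p+2)(p-1)}2\mu,\qquad 1-\tfrac{p(p-1)}2\mu,\qquad 1+\tfrac{p-1}2\mu,\qquad 1-\mu.
\end{equation}
\end{notation}

\begin{notation}[Warped products]\label{not:warped}
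Let $g=\gamma+r^2g_S$ be an arbitrary warped product over a surface. Then $\Rc+(p+1)g=\mathcal E+\epsilon\,g_S$, where the trace-free part of the horizontal tensor $\mathcal E$ is $\mathcal E^\circ=-\frac pr(\Hess_\gamma r)^\circ$, and
\[
\epsilon=(p-1)(1-|\nabla r|^2)+(p+1)r^2-r\tr\Hess_\gamma r.
\]
We define the mass function $\fm=r^{p-1}(r^2+1-|\nabla r|^2)$ and the tensor
\[
S=\Hess_\gamma r-\frac{(p-1)(1-|\nabla r|^2)+(p+1)r^2}{2r}\,\gamma.
\]
It follows from the definitions that
\begin{equation}\label{eq:mass}
S=-\frac rp\,\mathcal E^\circ-\frac{\epsilon}{2r}\,\gamma,\qquad
d\fm=-2r^{p-1}S(\nabla r,\cdot),
\end{equation}
and
\begin{equation}\label{eq:logr}
-\Delta_g\log r=p+1+(p-1-\epsilon)\,r^{-2}.
\end{equation}
For $g^a$, the quantities $\mathcal E$, $\epsilon$ and $S$ vanish, and $\fm=m$.
\end{notation}

\section{Spectral estimates for the model metrics}\label{sec:spectral}

In this section we prove Theorem~\ref{thm:model}. We abbreviate $g=g^a$, $P=P_g=\nabla^*\nabla-2\Ro$ and $Q=Q_g$. The curvature tends to $-1$ at infinity, so \eqref{eq:weitz} places the essential spectrum of $P$ in $[n-2,\infty)$. The operator $P$ commutes with $G$ and preserves the trace-free tensors. On pure trace tensors it acts as $\Delta+2(n-1)$. Hence we may work with trace-free tensors in a single isotypic component of $G$.

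\subsection{Reduction to small Casimir eigenvalues}
We denote by $\nabla^{\mathrm h}$ and $\nabla^{\mathrm v}$ the covariant derivatives in horizontal and vertical directions, and we set
\[
D=2(p-1)\quad\text{if }p\geq3,\qquad\qquad D=\frac{9z}{1+3z}\quad\text{if }p=2.
\]

\begin{lemma}\label{lem:hardy}
Every trace-free $h\in H^1$, written as in \eqref{eq:split}, satisfies
\begin{equation}\label{eq:hardy}
Q(h)\geq\int_X r^{-2}\Big(|r\nabla^{\mathrm v}h|^2+(p-2)x^2|h|^2+(p+1)z|C|^2-D\varphi^2\Big).
\end{equation}
The inequality is strict unless $A=\widehat B=C=0$.
\end{lemma}

\begin{proof}
The splitting \eqref{eq:split} is parallel in horizontal directions. Let $s$ be one of its summands, and let $f(r)>0$ be such that $|\nabla f|/f$ and $\Delta f/f$ are bounded. Integration by parts gives
\[
\int_X|\nabla^{\mathrm h}s|^2=\int_X\frac{\Delta f}{f}|s|^2+\int_Xf^2|\nabla^{\mathrm h}(s/f)|^2.
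\]
By \eqref{eq:powers} and \eqref{eq:Ro}, we have $r^2(\Delta f/f-2\Ro)=(p-2)x^2+W$ on $s$, where $W$ is as follows:
\[
\begin{array}{c|ccccc}
s&A&\widehat B&C&\varphi\Theta&\varphi\Theta\\ \hline
f&r^{-1}&r^{-1}&r^{-1}&r^{-p}&r^{-1}\\
W&(p^2-1)z&0&(p+1)z&-2(p-1)&-(p^2-1)z
\end{array}
\]
For $p\geq3$ we use the first four columns. For $p=2$ we treat $\varphi\Theta$ with $f=r^{-1}+3mr^{-2}=r^{-1}(1+3z)$. Averaging the last two columns with weights $3z$ and $1$ then gives $W=-9z/(1+3z)$. This proves \eqref{eq:hardy}.

If equality holds, then for $s=A,\widehat B,C$ the function $r|s|$ is constant on almost every horizontal plane. Since $r^{-1}\notin L^2(X)$, this forces $s=0$.
\end{proof}

\begin{proposition}\label{prop:sufficient}
Let $\pi$ be an irreducible representation of $G$ other than $\pi_0$ and $\pi_1$. Then $Q(h)>0$ for every non-zero trace-free $h\in H^1$ of type $\pi$.
\end{proposition}

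\begin{proof}
If $\pi$ is not spherical, then $\varphi=0$ and Lemma~\ref{lem:hardy} gives the result. Suppose that $\pi=\pi_\ell$ with $\ell\geq2$, so that $\lambda:=\lambda^\pi\geq2(p+1)>D$. If $h=\varphi\Theta$, the right-hand side of \eqref{eq:hardy} is at least $\int_X r^{-2}(\lambda-D)\varphi^2>0$. Otherwise \eqref{eq:hardy} is strict. It then suffices to show that the expression in parentheses has non-negative integral $I$ over each fibre with $r>a$.

We identify the fibre with the unit sphere through an orthonormal vertical frame $(v_i)$. Write $\widehat B=\frac1{\sqrt2}\sum_{\alpha=1}^2(e_\alpha\otimes B_\alpha+B_\alpha\otimes e_\alpha)$, and put $B=B_1$ and $\kappa=\sqrt{n/p}$. The operator $r\nabla_{v_i}$ is the covariant derivative $\nabla_i$ of the unit sphere plus $x$ times the infinitesimal rotation $e_1\mapsto v_i$, $v_i\mapsto-e_1$. Hence $r\nabla_{v_i}h$ has the following mutually orthogonal components:
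\begin{itemize}
\item its $\varphi$-component is $\nabla_i\varphi-\kappa x\,B(v_i)$;
\item its $B_1$-component is $\nabla_iB-\sqrt2\,x\,C(v_i)+\theta\,v_i$, for a function $\theta$ independent of $i$;
\item its $C$-component is $\nabla_iC+\frac x{\sqrt2}\big(v_i\otimes B+B\otimes v_i-\frac2pB(v_i)\,\mathrm{Id}\big)$.
\end{itemize}
We regard the second as a $2$-tensor and keep only its trace-free symmetric part $\mathcal DB-\sqrt2\,xC$. After summing over $i$ and integrating, the squared norm of the third is
\[
\|\nabla C\|^2+(p-1)\kappa^2x^2\|B\|^2-2\sqrt2\,x\,\langle\mathcal DB,C\rangle_{L^2}.
\]
For the first, put $\rho=D/(\lambda-D)$. Young's inequality and \eqref{eq:casimir} give
\[
\|d\varphi-\kappa xB\|^2\geq D\|\varphi\|^2-\rho\,\kappa^2x^2\|B\|^2.
\]
Adding these terms and using \eqref{eq:casimir} again, we obtain
\[
I\geq(\zeta^2+b\,x^2)\|B\|^2+(c+p\,x^2)\|C\|^2-4\sqrt2\,\zeta x\,\|B\|\,\|C\|,
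\]
where
\[
b=\kappa^2(p-1-\rho)+p-2,\qquad c=\lambda-2p+(p+1)z>0.
\]
We pair $\zeta^2\|B\|^2$ with $p\,x^2\|C\|^2$, and $b\,x^2\|B\|^2$ with $c\|C\|^2$. This shows that $I\geq0$ provided that $b\geq0$ and
\begin{equation}\label{eq:test}
\sqrt p+\sqrt{bc}/\zeta\geq2\sqrt2 .
\end{equation}

\smallskip\noindent$\bullet$
$p\geq3$: Since $\lambda\geq2p+2$, we have $\rho\leq\frac{p-1}2$. Therefore
\[
b\geq\frac{(p+2)(p-1)}{2p}+p-2,\qquad
\frac c{\zeta^2}\geq\frac{p(\lambda-2p)}{(p-1)(\lambda-p)}\geq\frac{2p}{(p+2)(p-1)}.
\]
Thus $bc/\zeta^2\geq1+\frac{2p(p-2)}{(p+2)(p-1)}\geq\frac85$, and $\sqrt3+\sqrt{8/5}>2\sqrt2$.

\smallskip\noindent$\bullet$
$p=2$: Here $b=2(1-\rho)$ and $c=\lambda-4+3z$, and \eqref{eq:test} reads $bc\geq\lambda-2$. If $\ell=2$, then $\lambda=6$ and $\rho=3z/(2+3z)$, so $bc=4$. If $\ell\geq3$, then $\lambda\geq12$ and $D\leq3$. Hence $\rho\leq\frac13$ and $bc\geq\frac43(\lambda-4)\geq\lambda-2$.
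\end{proof}

\subsection{The two remaining representations}
The next statement is a linearized Birkhoff theorem. Results of this kind appear in \cite{CDK,Klinger}; we give a direct proof.

\begin{proposition}\label{prop:low}
The $L^2$ kernel of $P$ contains no non-zero tensor of type $\pi_1$. Its subspace of type $\pi_0$ is trivial if $a\neq a_*$, and has dimension at most one if $a=a_*$.
\end{proposition}

\begin{proof}
Let $h\in L^2$ with $Ph=0$. By Lemma~\ref{lem:TT}, $h$ is a TT-tensor, so it solves the linearized Einstein equation. On a smoothly conformally compact Einstein $n$-manifold, the elements of the $L^2$ kernel of $P$ and their covariant derivatives decay like any power less than $n-1$ of a boundary defining function \cite[Thm.~C and Prop.~D]{Lee}. Since $1/r$ is such a function,
\begin{equation}\label{eq:decay}
|h|+|\nabla h|=O(r^{-5/2}).
\end{equation}
A dot will denote a first variation.

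\smallskip\noindent$\bullet$
\emph{The trivial representation.}
Here $h=H+u\,r^2g_S$, with $H$ and $u$ defined on $\R^2$ and $\tr H=-pu$. This is the variation of warped products given by $\dot\gamma=H$ and $\dot r=ru/2$. By \eqref{eq:mass}, $\dot\fm$ is a constant, which we write as $cm$. Put
\[
\nu=\frac{V'}{2r}-\frac V{r^2}=\frac{p+1}2\mu-\frac1{r^2},\qquad H_{\alpha\beta}=H(e_\alpha,e_\beta).
\]
The variation of $|\nabla r|^2=r^2+1-\fm\,r^{1-p}$ is
\begin{equation}\label{eq:H11}
\frac V{r^2}H_{11}=\langle\nabla u,\nabla\log r\rangle-\nu u+c\mu.
\end{equation}
As $h$ is a TT-tensor, the variation of the Laplacian is $\dot\Delta f=\langle h,\Hess_g f\rangle$. Moreover, $\langle h,\Hess_g\log r\rangle=-p\nu u-Vr^{-2}H_{11}$. The variation of \eqref{eq:logr} is therefore
\[
\Delta u=2(p-1)r^{-2}u+2p\nu u+2Vr^{-2}H_{11}.
\]
Eliminating $H_{11}$ by \eqref{eq:H11}, we find that on all of $X$
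\[
\mathcal Lu:=\Delta u-2\langle\nabla u,\nabla\log r\rangle-(p^2-1)\mu u=2c\mu.
\]
By \eqref{eq:powers}, $\mathcal L\mu=2(p+1)\mu$. Hence $\mathcal L$ annihilates both $u-\frac c{p+1}\mu$ and the positive function $\mu+\frac2{p-1}$. Their quotient solves an elliptic equation without term of order zero, and it tends to $0$ at infinity. The maximum principle gives $u=\frac c{p+1}\mu$.

Letting $r\to a$ in \eqref{eq:H11}, we obtain $c\,(\nu(a)-p-1)=0$. Since $2\nu(a)=p+1+(p-1)a^{-2}$, either $c=0$ or $a=a_*$.

It remains to see that $c=0$ implies $h=0$. In that case $u=0$, so $H_{11}=0$ by \eqref{eq:H11}, and $H_{22}=0$ because $\tr H=0$. The $e_2$-component of $\delta h=0$ becomes $\partial_r(Vr^pH_{12})=0$. As $V(a)=0$ and $H$ is bounded, $H_{12}=0$.

\smallskip\noindent$\bullet$
\emph{The standard representation.}
Let $Y\neq0$ be a linear function on $S^p$, so that $\Hess Y=-Yg_S$. Each copy of $\pi_1$ contains a non-zero vector fixed by the stabilizer of $Y$. By Notation~\ref{not:reps}, it is thus enough to consider
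\[
h=YH+r^2(\eta\otimes dY+dY\otimes\eta)+uY\,r^2g_S,
\]
with $H$, $\eta$ and $u$ defined on $\R^2$. Given a vector field $\xi$ and a function $\psi$ on $\R^2$, let $Z=Y\xi+\psi\operatorname{grad}_{g_S}Y$. The Lie derivative $L_Zg$ has the same form as $h$, with data
\begin{equation}\label{eq:gauge}
H=L_\xi\gamma,\qquad\eta=d\psi+r^{-2}\xi,\qquad u=2\,\xi(r)/r-2\psi.
\end{equation}

We first show that $h=L_Zg$ on $\{r>a\}$ for some such $Z$. The last two equations in \eqref{eq:gauge} are equivalent to
\begin{equation}\label{eq:psi}
\xi=r^2(\eta-d\psi),\qquad\psi+rV\psi_r=r\,\eta(\nabla r)-u/2 .
\end{equation}
They can be solved on $\{r>a\}$ with arbitrary values of $\psi$ on a circle $r=r_0$. A solution of the homogeneous system has $\xi(r)=r\psi$, so by \eqref{eq:V} it satisfies
\[
(L_\xi\gamma)(\nabla r,\nabla r)=2V\partial_r(r\psi)-rV'\psi=-(p+1)z\,\psi .
\]
As $z>0$, we can choose the values on the circle so that $h-L_Zg=YF$, where $F$ is horizontal and $F(\nabla r,\nabla r)=0$ at $r=r_0$.

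The tensor $YF$ solves the linearized Einstein equation. The variation of $\Rc+(p+1)g$ along $YF$ equals $Y$ times its variation along the warped products $\dot\gamma=F$, $\dot r=0$, plus the terms in which $Y$ is differentiated. These terms are (cf.\ \cite{KI})
\[
\frac p{2r^2}\,YF+\frac12\,Y\tr F\;g_S+\frac12(\omega\otimes dY+dY\otimes\omega),
\]
where
\[
\omega=\dv_\gamma F-d\tr F+(p-2)F(\nabla\log r,\cdot)+\tr F\;d\log r.
\]
Hence $\dot{\mathcal E}=-\frac p{2r^2}F$, $\dot\epsilon=-\frac12\tr F$ and $\omega=0$. By \eqref{eq:mass} and the definition of $\fm$,
\[
\dot S=\frac F{2r},\qquad d\dot\fm=-r^{p-2}F(\nabla r,\cdot),\qquad\dot\fm=r^{p-1}F(\nabla r,\nabla r).
\]
Thus $rV\partial_r\dot\fm=-\dot\fm$. Since $\dot\fm$ vanishes at $r_0$, it vanishes identically, and so $F(\nabla r,\cdot)=0$. The definition of $S$ now gives $\dot S=\frac12\nabla_{\nabla r}F$, whence $rV\partial_r\tr F=\tr F$. On the other hand, $\omega(\nabla r)=0$ reads $rV\partial_r\tr F=(V-\frac12rV')\tr F$. By \eqref{eq:V} we get $\tr F=0$, and therefore $F=0$.

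Since $h=L_Zg$, the tensor $\nabla^2Z$ is a linear expression in $Z$ and $\nabla h$ with coefficients smooth on $X$. Integrating along radial geodesics shows that $Z$ and all its derivatives are bounded near $\{r=a\}$. This submanifold has codimension two, so $Z$ extends smoothly to $X$.

We next show that $Z$ decays. By \eqref{eq:decay}, the form $r^2\eta$, its covariant derivative, and the right-hand side of the second equation in \eqref{eq:psi} are $O(r^{-3/2})$. The $(e_2,e_2)$-component of $H=L_\xi\gamma$ is
\[
r^2\big(V^{-1}\psi_{\tau\tau}+\tfrac12V'\psi_r\big)=\nabla(r^2\eta)(e_2,e_2)-\tfrac12H(e_2,e_2).
\]
Eliminating $\psi_r$ by \eqref{eq:psi}, we obtain
\[
\psi_{\tau\tau}-\frac{V'}{2r}\,\psi=O(r^{-3/2}).
\]
The coefficient $V'/2r$ is bounded and at least $1$, and $\psi$ is periodic in $\tau$. The maximum principle on each circle gives $\psi=O(r^{-3/2})$. The same bound follows for $\psi_{\tau\tau}$ and $\psi_\tau$, and \eqref{eq:psi} gives $\psi_r=O(r^{-9/2})$. Hence $|d\psi|=O(r^{-5/2})$ and $|Z|=O(r^{-1/2})$.

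Finally, $0=\mathcal B_gh=\nabla^*\nabla Z+(n-1)Z$. The maximum principle for $|Z|^2$ yields $Z=0$, so $h=0$.
\end{proof}

\subsection{The number of negative eigenvalues}
Let $\sigma_1(a)\leq\sigma_2(a)$ be the first two min-max values of $Q_{g^a}$. Those smaller than $n-2$ are eigenvalues. We identify the different models by taking $\sqrt{r-a}$ and $2\pi\tau/\beta(a)$ as polar coordinates on $\R^2$. Then $g^a$ depends continuously on $a$ in the uniform $C^2$ norm, so $\sigma_1$ and $\sigma_2$ are continuous. By Propositions~\ref{prop:sufficient} and \ref{prop:low}, neither vanishes for $a\neq a_*$, and they do not both vanish at $a_*$.

\smallskip\noindent$\bullet$
\emph{Large $a$.}
Let $h$ be trace-free. The first scalar in \eqref{eq:Ro} is the largest. The integration by parts in Lemma~\ref{lem:hardy} with $f=r^{-p-1}$, and the inequality \eqref{eq:weitz}, give respectively
\begin{align*}
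Q(h)&\geq\int_X\big(-2-2(p+1)r^{-2}+(p+3)\mu\big)|h|^2,\\
Q(h)&\geq\int_X\big(p-\tfrac{(p+2)(p-1)}2\mu\big)|h|^2.
\end{align*}
Adding $p-1$ times the first to twice the second, we get
\[
(p+1)\,Q(h)\geq\int_X\big(2+(p-1)\mu-2(p^2-1)r^{-2}\big)|h|^2.
\]
Hence $\sigma_1(a)>0$ for $a\geq p$.

\smallskip\noindent$\bullet$
\emph{Small $a$.}
Take $h=r^{-n}\Theta$. Since $|\nabla\Theta|^2=nV/r^2$, we have
\[
|\nabla h|^2-2\langle\Ro h,h\rangle=\big((n+2)(n-1)+n(n+1)r^{-2}-2n(n-1)\mu\big)\,r^{-2n}.
\]
Integration against $r^{n-2}dr$ over $[a,\infty)$ gives
\begin{equation}\label{eq:negative}
\sigma_1(a)\leq\frac{Q(h)}{\|h\|^2}=n-1-\frac{(n+1)(n-3)}{(n+3)\,a^2},
\end{equation}
which tends to $-\infty$ as $a\to0$.

\smallskip
By continuity, $\sigma_1$ is positive on $(a_*,\infty)$, negative on $(0,a_*)$, and zero at $a_*$. Then $\sigma_2(a_*)>0$, so $\sigma_2>0$ everywhere. This completes the proof of Theorem~\ref{thm:model}.

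\section{Hyperbolic manifolds with wide tubes}\label{sec:tubes}

In Fermi coordinates about a geodesic, the metric of $\HH^n$ is given by \eqref{eq:model} with $V=r^2+1$, $r\geq0$ and $\tau\in\R$. We denote by $T_\beta(R)$ the quotient of $\{r\leq R\}$ by $\tau\mapsto\tau+\beta$. The proof below adapts the argument of \cite{BT}.

\begin{proposition}\label{prop:tubes}
There are arbitrarily small $\beta\in(0,1)$ with the following property. For all $k\geq1$ and $R>0$, some closed, connected, orientable hyperbolic $n$-manifold of injectivity radius at least $\beta/4$ contains $k$ disjoint isometric copies of $T_\beta(R)$.
\end{proposition}

\begin{proof}
Let $\mathbb F=\mathbb Q(\sqrt2)$ and $\mathcal O=\Z[\sqrt2]$. We realize $\HH^n$ by means of the form $\langle v,v\rangle=-\sqrt2\,v_0^2+v_1^2+\dots+v_n^2$, whose Galois conjugate is positive definite. In the identity component $\SO_0(n,1)$ of its orthogonal group, the $\mathbb F$-points are dense, and the $\mathcal O$-points form a cocompact lattice $\Gamma$. A spacelike vector $v$ defines a hyperplane $\Pi_v$. Whenever $|\langle v,w\rangle|>|v||w|$, the distance between $\Pi_v$ and $\Pi_w$ has hyperbolic cosine $|\langle v,w\rangle|/(|v||w|)$.

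Choose two hyperplanes with normals in $\mathbb F^{n+1}$ at a small positive distance, and call this distance $\beta/2$. In Fermi coordinates about their common perpendicular, they are $\{\tau=0\}$ and $\{\tau=\beta/2\}$. Given $R$, consider the union of two half-spaces and a compact cylinder,
\[
U=\{\tau\leq0\}\cup\{0\leq\tau\leq\beta/2,\ r\leq R\}\cup\{\tau\geq\beta/2\}.
\]
The closure of $U$ misses some point of $\partial\HH^n$. Hence loxodromic isometries move $U$ into arbitrarily small neighbourhoods of any other boundary point. By density, there are $k$ images of $U$ under $\mathbb F$-points of $\SO_0(n,1)$ at mutual distances at least $1$. Let $\mathcal V\subset\mathcal O^{n+1}$ consist of one normal for each of their $2k$ hyperplanes, and let $\Omega$ be a ball containing their $k$ cylinders.

Let $\Gamma(q)$ be the principal congruence subgroup of level $q\in\mathbb N$. For $\phi\in\Gamma(q)$ and $v,w\in\mathcal V$, the number
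\[
t=\langle\phi v,w\rangle-\langle v,w\rangle
\]
lies in $q\mathcal O$. Since the conjugate form is definite, the Galois conjugate of $t$ is bounded by a constant $c$ depending only on $\mathcal V$. Taking the norm to $\mathbb Q$, we see that $t=0$ or $|t|\geq q^2/c$. If $v=w$ and $t=0$, then $\phi v=v$, by the equality case of the Cauchy--Schwarz inequality for the conjugate form. For large $q$, we conclude that
\begin{itemize}
\item distinct hyperplanes $\phi\Pi_v$, with $\phi\in\Gamma(q)$ and $v\in\mathcal V$, are at distance at least $\beta/2$;
\item the only ones that meet $\Omega$ are the $\Pi_v$, because $\phi\Pi_v$ is either equal to $\Pi_v$ or very far from it.
\end{itemize}
The groups $\Gamma(q)$ are normal in the cocompact group $\Gamma$, and each non-trivial element lies in only finitely many of them. So for large $q$ the quotient $N_0=\Gamma(q)\backslash\HH^n$ is a closed orientable manifold, with injectivity radius greater than $1+\operatorname{diam}\Omega$.

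The hyperplanes project to disjoint closed totally geodesic hypersurfaces of $N_0$. We cut $N_0$ along them. The part of $\Omega$ outside the $2k$ open half-spaces is convex and contains the $k$ cylinders, so the cylinders lie in a single piece $N_1$. Let $N$ be the double of $N_1$ along its boundary. It is closed, connected, orientable and hyperbolic, and each cylinder doubles to a copy of $T_\beta(R)$.

A closed geodesic of $N$ that does not cross $\partial N_1$ gives a closed geodesic of $N_0$ of the same length. One that crosses $\partial N_1$ contains an arc which lifts to a segment joining two distinct hyperplanes of the family. In both cases its length is at least $\beta/2$, which gives the bound on the injectivity radius.
\end{proof}

\section{Closed Einstein manifolds}\label{sec:gluing}

In this section we prove Theorem~\ref{thm:main}. Fix $n$, $k$ and $\Lambda$. By \eqref{eq:beta} and \eqref{eq:negative}, we can choose $\beta$ in Proposition~\ref{prop:tubes} so small that the two solutions $a_\pm$ of $\beta(a)=\beta$ satisfy
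\[
a_-<a_*<1<a_+,\qquad\sigma_1(a_-)<-\Lambda-1.
\]
From now on, $R$ is a large parameter. All constants are independent of $R$, and $o(1)$ refers to $R\to\infty$.

\subsection{Approximate solutions}
Let $N$ be given by Proposition~\ref{prop:tubes}, with $k$ disjoint copies of $T_\beta(4R)$. We replace each of them by $D^2\times S^p$, glued by the identity of $(\R/\beta\Z)\times S^p$. The result is a closed, connected, orientable manifold $M$.

Fix $j\in\{0,\dots,k\}$. We put $a_l=a_-$ for $1\leq l\leq j$ and $a_l=a_+$ for $j<l\leq k$, and write $m_l$ for the corresponding masses. Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. On the $l$-th new piece we define $\bar g$ by \eqref{eq:model}, for $a_l\leq r\leq4R$, with $V$ replaced by
\[
\bar V=r^2+1-\chi(r/R)\,m_l\,r^{3-n}.
\]
On the rest of $M$, we let $\bar g$ be the hyperbolic metric.

On $\{R\leq r\leq4R\}$, the difference $\bar g-g^{a_l}$ and each of its covariant derivatives are $O(R^{1-n})$. Together with Proposition~\ref{prop:tubes}, this shows that $(M,\bar g)$ has bounded geometry, uniformly in $R$. Hence the constants in the Sobolev embeddings, multiplication inequalities and elliptic estimates are uniform. The error $\Rc(\bar g)+(n-1)\bar g$ is supported in the $k$ regions $\{R\leq r\leq2R\}$, whose volume is $O(R^{n-1})$. Therefore, for every integer $s\geq0$,
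\begin{equation}\label{eq:error}
\|\Rc(\bar g)+(n-1)\bar g\|_{H^s}=O(R^{(1-n)/2}).
\end{equation}

\begin{lemma}\label{lem:gap}
There is $c_0>0$ such that, for large $R$, the first $j$ eigenvalues of $P_{\bar g}$ are less than $-\Lambda-1$, and all the others are at least $c_0$.
\end{lemma}

\begin{proof}
Choose a compactly supported tensor on $(X,g^{a_-})$ with Rayleigh quotient less than $-\Lambda-1$. For large $R$, it can be placed in each of the first $j$ pieces. The copies have disjoint supports, so the first assertion follows from the min-max principle.

Take smooth functions with $\chi_0^2+\dots+\chi_k^2=1$ such that, for $l\geq1$, the function $\chi_l$ is supported in the region $\{r\leq R\}$ of the $l$-th piece and equals $1$ on $\{r\leq\sqrt R\}$. If we take them to be fixed functions of $\log r/\log R$, then $|d\chi_l|=O(1/\log R)$. Thus
\[
Q_{\bar g}(h)=\sum_{l=0}^kQ_{\bar g}(\chi_lh)-\sum_{l=0}^k\int_M|d\chi_l|^2|h|^2
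\geq\sum_{l=0}^kQ_{\bar g}(\chi_lh)-o(1)\|h\|^2 .
\]
On the support of $\chi_0$ the sectional curvatures are $-1+o(1)$, so \eqref{eq:weitz} gives $Q_{\bar g}(\chi_0h)\geq\|\chi_0h\|^2$. For $l\geq1$, we regard $\chi_lh$ as a tensor on $(X,g^{a_l})$. We impose the $j$ linear conditions that $\chi_1h,\dots,\chi_jh$ be orthogonal to the negative eigentensor of $P_{g^{a_-}}$. Then $Q_{\bar g}(\chi_lh)\geq2c_0\|\chi_lh\|^2$ for all $l$, where
\[
2c_0=\min\{1,\sigma_2(a_-),\sigma_1(a_+)\}.
\]
This number is positive by Theorem~\ref{thm:model}. Hence $Q_{\bar g}(h)\geq c_0\|h\|^2$ on a subspace of codimension at most $j$, which proves the second assertion.
\end{proof}

\subsection{The Einstein metrics and their coindex}
Fix an integer $s>\frac n2+2$. We use the Bianchi gauge, as in \cite{Biquard,Anderson}. For $g=\bar g+h$, let
\[
\Phi(h)=\Rc(g)+(n-1)g+\delta_g^*\,\mathcal B_{\bar g}h=\Phi(0)+\tfrac12P_{\bar g}h+\mathcal N(h).
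\]
The operator $\Phi$ is quasilinear of second order, and $H^s$ is an algebra. So on a fixed small ball of $H^{s+2}$ we have
\[
\|\mathcal N(h)-\mathcal N(h')\|_{H^s}\leq c_1\big(\|h\|_{H^{s+2}}+\|h'\|_{H^{s+2}}\big)\|h-h'\|_{H^{s+2}}.
\]
By Lemma~\ref{lem:gap}, the self-adjoint operator $P_{\bar g}$ has a uniformly bounded inverse on $L^2$. By elliptic estimates, $P_{\bar g}^{-1}\colon H^s\to H^{s+2}$ is uniformly bounded too. In view of \eqref{eq:error}, for large $R$ the map $h\mapsto-2P_{\bar g}^{-1}(\Phi(0)+\mathcal N(h))$ is a contraction of a ball of radius $O(R^{(1-n)/2})$. Its fixed point satisfies
\begin{equation}\label{eq:small}
\Phi(h)=0,\qquad\|h\|_{H^{s+2}}+\|h\|_{C^4}=O(R^{(1-n)/2}),
\end{equation}
and it is smooth by elliptic regularity.

Put $g_j=\bar g+h$ and $\alpha=\mathcal B_{\bar g}h$. We apply $\mathcal B_{g_j}$ to the equation $\Phi(h)=0$. The contracted Bianchi identity gives $\nabla^*\nabla\alpha-\Rc(\alpha)=0$ with respect to $g_j$. For large $R$ the tensor $\Rc(g_j)$ is negative definite, so $\alpha=0$. Hence $\Rc(g_j)=-(n-1)g_j$.

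By \eqref{eq:small}, the $L^2$ norms of $g_j$ and $\bar g$ agree up to a factor $1+o(1)$, and
\[
|Q_{g_j}(h')-Q_{\bar g}(h')|\leq o(1)\|h'\|_{H^1}^2\leq o(1)\big(Q_{\bar g}(h')+c_2\|h'\|^2\big)
\]
for all $h'$. Lemma~\ref{lem:gap} and the min-max principle show that, for large $R$, the first $j$ eigenvalues of $P_{g_j}$ are less than $-\Lambda$ and the others are positive. By Lemma~\ref{lem:TT}, the eigentensors with negative eigenvalue are TT-tensors. Since $\Delta_L=P_{g_j}+2E$ and $E<0$, this proves parts (1) and (2) of Theorem~\ref{thm:main}.

\subsection{Volumes}
Consider the functional
\[
\mathcal A(g)=\int_M\big(\Scal(g)+(n-1)(n-2)\big)\,d\vol_g .
\]
Its gradient is a pointwise linear expression in $\Rc(g)+(n-1)g$. Along the segment from $\bar g$ to $g_j$, this tensor is $O(R^{(1-n)/2})$ in $L^2$, by \eqref{eq:error} and \eqref{eq:small}. The Cauchy--Schwarz inequality then gives
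\[
-2(n-1)\vol(g_j)=\mathcal A(g_j)=\mathcal A(\bar g)+O(R^{1-n}).
\]

On the $l$-th piece, the volume element of $\bar g$ is $r^p\,dr\,d\tau\,d\vol_{g_S}$, exactly as on the hyperbolic tube. Writing $w=\beta\vol(g_S)$, we obtain
\[
\vol(\bar g)=\vol(N)-\frac w{n-1}\sum_{l=1}^ka_l^{n-1}.
\]
On the same piece, $\Scal(\bar g)=-r^{-p}(r^p\bar V)''+p(p-1)r^{-2}$, so that
\[
\Scal(\bar g)+n(n-1)=m_l\,r^{-p}\big(r\,\chi(r/R)\big)''.
\]
The integral of this function is $-wm_l$. Hence $\mathcal A(\bar g)=-2(n-1)\vol(\bar g)-w\sum_lm_l$, and
\[
\vol(g_j)=\vol(N)+\frac w{2(n-1)}\sum_{l=1}^ka_l^{n-3}(1-a_l^2)+O(R^{1-n}).
\]
Up to normalization, each summand is the action computed in \cite{HP} for $n=4$. It is positive for $a_l=a_-$ and negative for $a_l=a_+$. Thus $\vol(g_{j+1})-\vol(g_j)$ tends to a positive limit as $R\to\infty$. The manifold $M$ does not depend on $j$, so choosing one $R$ that is large enough for all $j$ completes the proof of Theorem~\ref{thm:main}.

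\end{document}
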